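\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,stmaryrd,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ot}{\widetilde O}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Sr}{S^{\mathrm{ring}}}
\newcommand{\Sb}{S^{\mathrm{bulk}}}

\title{Shock Fluctuations and a Phase Transition in the Partially Asymmetric Exclusion Process with a Blockage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stationary partially asymmetric simple exclusion process with $N$ particles on a ring of $L$ sites with one slow bond. In 1992 Janowsky and Lebowitz predicted that, when the slow bond separates the ring into a dilute and a dense region, the shock between them fluctuates on the scale $L^{1/3}$ at half filling and on the scale $L^{1/2}$ at other densities. We prove this for every asymmetry $q\in(0,1)$ throughout the phase-separated regime, and we identify the limit laws. The fluctuations are Gaussian when $|L-2N|\gg L^{2/3}$. When $L-2N=O(L^{2/3})$, the limit is a difference of two variational problems, built from independent Airy$_2$ processes and one shared Brownian motion. No last passage representation of the model is known. In its place we construct approximate geodesics with polylogarithmic errors. They also give a central limit theorem, with positive variance, for the current through a slow bond on $\Z$ whenever that bond lowers the current.
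\end{abstract}

\section{Introduction}

The asymmetric simple exclusion process (ASEP) is a basic model of the Kardar--Parisi--Zhang (KPZ) universality class. Its height function develops fluctuations of order $t^{1/3}$ along characteristics, and noise in the initial data is transported along the same lines. A shock records the difference between the fluctuations carried by the two characteristics that meet there. For product initial data the transported noise dominates, and the shock is Gaussian on the scale $t^{1/2}$ \cite{FF}. Van Beijeren \cite{vB} predicted the scale $t^{1/3}$ in the absence of this noise. Ferrari and Nejjar \cite{FN} obtained limit laws on that scale for the totally asymmetric process (TASEP).

Janowsky and Lebowitz \cite{JL} found both exponents in a single stationary system. They considered ASEP on a ring, with arbitrary asymmetry, and multiplied both jump rates across one bond by $r<1$. For a range of densities this blockage splits the ring into a dilute region and a dense region. Their simulations and heuristics indicated that the shock between the regions fluctuates like $L^{1/2}$ in general, but like $L^{1/3}$ at half filling.

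The blockage destroys the known exact formulas, and the stationary measure is not explicit. Hydrodynamic limits were obtained by Sepp\"al\"ainen \cite{Sep} and Bahadoran \cite{Bah}. For TASEP, Basu, Sidoravicius and Sly \cite{BSS} proved that every $r<1$ lowers the current. Basu, Sarkar and Sly \cite{BSaS} then used the pinning of geodesics to construct invariant measures on $\Z$. Both papers rely on last passage percolation, and \cite{BSaS} points out that the method does not apply to ASEP. To our knowledge, the order of the shock fluctuations has not been determined for any partially asymmetric process with a blockage.

We prove the prediction for these processes in Theorem~\ref{thm:main}. The strategy comes from Zhang's study of half-space models \cite{Zh}. There a path is cut at its visits to the boundary, the remaining legs are compared with a coupled full-space model, and the shape function decides which visits are affordable. The limit law then results from a competition between Gaussian boundary noise and KPZ bulk noise.

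In our setting the slow bond plays the role of the boundary. It emits characteristics with velocities $\pm\beta$, which meet at the shock. If $d=L-2N$, their departure times differ by $d/\beta^2$. Each characteristic carries the Gaussian fluctuation of the current at its departure time, together with a bulk fluctuation of order $L^{1/3}$.

\begin{itemize}
\item If $|d|\gg L^{2/3}$, the two Gaussian terms differ by order $|d|^{1/2}\gg L^{1/3}$, and the shock is Gaussian.
\item If $d=0$, the Gaussian terms cancel to leading order, as anticipated in \cite{JL}. However, each departure time is optimized over a window of length $L^{2/3}$. The noise of the slow bond on that window has order $L^{1/3}$, so it survives as a Brownian motion shared by the two sides.
\item If $d$ has order $L^{2/3}$, the two windows are shifted against each other, which gives a one-parameter crossover.
\end{itemize}

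The main obstacle is that ASEP has no paths to cut. Aggarwal, Corwin and Hegde \cite{ACH2} showed that a bound on overtaking among second- and third-class particles gives an approximate variational formula. The comparison with blocking measures behind that bound goes back to \cite{FKS,BS}, and the homogeneous ring is studied in \cite{ACS}. We observe that the bound survives the blockage, because the ratio of left to right rates is unchanged. Applying the formula along a binary subdivision of time, we obtain one path on which \emph{every} segment is optimal up to a polylogarithmic error (Lemma~\ref{lem:geo}). We also prove an exact form of the formula, valid when near-minimizers are confined (Lemma~\ref{lem:comp}(b)). This form shows that the Gaussian variance is positive. The only integrable inputs are Theorems~\ref{thm:tail} and~\ref{thm:airy}, which concern homogeneous ASEP.

Phase separation requires that the blockage lower the maximal current. We verify this for $r<(1-q)/4$, and our results hold for every $r$ for which it is true. We do not address the separate question of whether it is true for all $r<1$. We locate the shock at the extremum of the height function, as is done for open ASEP in \cite{SY}, and we make no claim about second-class particles.

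\section{Model and Main Results}

\subsection{Notations}

Fix $q,r\in(0,1)$. Constants $C,c>0$ may depend on $q$, $r$ and the parameter $\delta$ below. Non-integer coordinates are rounded down, except where times are explicitly allowed to be real. We write $\llbracket a,b\rrbracket=[a,b]\cap\Z$.

Throughout, $n$ is a large parameter, equal to $L$ whenever the ring is involved, and $R=\lceil\log n\rceil^2$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-k})$ for every $k$, uniformly in the initial configuration. By a union bound, such statements hold simultaneously for all lattice points in $[-n^2,n^2]^2$, and we use them in that form. We write $Y=\Ot(y)$ if, for every $\varepsilon>0$, we have $|Y|\le n^\varepsilon y$ w.o.p.

\subsection{The exclusion process}

\begin{definition}[Clock fields]
A clock field assigns to each $x\in\Z$ two independent Poisson processes on $\R$: an up clock of rate $c_x/(1-q)$ and a down clock of rate $qc_x/(1-q)$.
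\begin{itemize}[nosep]
\item In a \emph{bulk} field the sites are independent and $c_x=1$.
\item In a \emph{line} field the sites are independent, $c_0=r$, and $c_x=1$ otherwise.
\item In a \emph{ring} field the clocks are $L$-periodic and independent within a period, with $c_x=r$ on $L\Z$ and $c_x=1$ otherwise.
\end{itemize}
\end{definition}

A height function is a map $f:\Z\to\Z$ with $f(x)-f(x-1)=1-2\eta(x)$, where $\eta(x)\in\{0,1\}$. When the up clock at $x$ rings, $f(x)$ is replaced by $\min\{f(x-1),f(x+1)\}+1$. When the down clock rings, it is replaced by $\max\{f(x-1),f(x+1)\}-1$. Then $\eta$ is an ASEP in which the clocks at $x$ govern the bond $(x,x+1)$. Let $\Phi_{s,t}f$ be the height function at time $t$ started from $f$ at time $s$. Define the \emph{wedge solutions}
\[
S(y,s;x,t)=\bigl(\Phi_{s,t}|\cdot-y|\bigr)(x).
\]
A superscript on $S$ indicates the field. Put $Q(s,t)=S^{\mathrm{line}}(0,s;0,t)$. This is twice the net number of particles that cross the slow bond from step initial data.

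\begin{definition}[Shock position]
A configuration of $N$ particles on $\Z/L\Z$ corresponds to a height function with $h(0)=0$ and $h(x+L)=h(x)+d$, where $d=L-2N$. It evolves under the ring field. Let $\pi$ be the unique stationary law of the configuration. The shock position $X$ is the smallest maximizer of $h$ on $\llbracket0,L\rrbracket$.
\end{definition}

\subsection{Main results}

Our first result describes the slow bond on $\Z$. Without a blockage, the constant $\nu$ below would equal $1/2$.

\begin{theorem}\label{thm:line}
The limit $\nu=\lim_{t\to\infty}\E Q(0,t)/t$ exists, and
\[
r/2\le\nu\le\min\{1/2,\ 2r/(1-q)\}.
\]
If $\nu<1/2$, then $\sigma^2=\lim_{t\to\infty}\Var Q(0,t)/t$ exists in $(0,\infty)$, and $(Q(0,t)-\nu t)/\sqrt t$ converges in distribution to $\mathcal N(0,\sigma^2)$.
\end{theorem}

Set
\[
\beta=\sqrt{1-2\nu},\qquad x_*=\frac L2+\frac d{2\beta}.
\]
The two densities that carry the current of the slow bond are $(1\pm\beta)/2$. The phase-separated regime is where $N/L$ lies strictly between them, that is, $|d|<\beta L$.

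Let $\mathcal A^-,\mathcal A^+$ be stationary Airy$_2$ processes and let $B$ be a standard two-sided Brownian motion, all independent. For $\kappa>0$ and $\alpha\in\R$, define
\[
\xi_{\kappa,\alpha}=\sup_{u\in\R}\bigl\{\kappa B(u)+\mathcal A^-(u)-u^2\bigr\}
-\sup_{u\in\R}\bigl\{\kappa B(u-\alpha)+\mathcal A^+(u)-u^2\bigr\}.
\]
The first supremum has a law from the family studied in \cite{CFS}.

\begin{theorem}\label{thm:main}
Suppose that $\nu<1/2$. Fix $\delta>0$, and let $L\to\infty$ with $|d|\le(\beta-\delta)L$. The following hold under $\pi$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item W.o.p.,
\begin{align*}
h(x)&=\min\{\beta x,\ d+\beta(L-x)\}+\Ot(L^{1/2}),&&0\le x\le L,\\
h(x)&=h(X)-\beta|x-X|+O(L^{0.31}),&&|x-x_*|\le L^{0.51}.
\end{align*}
\item If $d/L^{2/3}\to a\in\R$, then
\[
\frac{X-x_*}{L^{1/3}}\xrightarrow{d}\frac{\nu^{2/3}}{2\beta^{4/3}}\,\xi_{\kappa,\alpha},
\qquad \kappa=\frac{\sigma}{\sqrt{\nu\beta}},\quad\alpha=\frac a{(\nu\beta)^{1/3}}.
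\]
The limit is not a constant.
\item If $|d|/L^{2/3}\to\infty$, then
\[
\frac{X-x_*}{|d|^{1/2}}\xrightarrow{d}\mathcal N\Bigl(0,\frac{\sigma^2}{4\beta^4}\Bigr).
\]
\end{enumerate}
\end{theorem}

Part (ii) with $d=0$ and part (iii) with $d$ proportional to $L$ are the two predictions of \cite{JL}. Part (i) shows that the interface is sharp on a scale smaller than its fluctuations.

\section{Couplings and Reduction to a Two-Sided Competition}

\subsection{Basic properties}

Both update rules are increasing in $f$ and commute with adding constants. Since $f\le f(y)+|\cdot-y|$, we have
\begin{equation}\label{eq:sub}
\Phi_{s,t}f(x)\le f(y)+S(y,s;x,t),\qquad S(p;p'')\le S(p;p')+S(p';p''),
\end{equation}
for space-time points $p,p',p''$ in time order. Down rings fix a wedge, so $S(y,s;x,t)\ge|x-y|$.

Solutions and $S$ are $1$-Lipschitz in each space variable. W.o.p.\ no site has more than $R/2$ rings in a time interval of length one. On that event, moving a time variable by at most one changes a solution, or $S$, by at most $R$. For the starting time of $S$, this follows from
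\[
|\cdot-y|\le\Phi_{s,s'}|\cdot-y|\le S(y,s;y,s')+|\cdot-y|.
\]

Let $V=e^2(1+q)/(1-q)$. A disagreement between two evolutions can reach $x$ from distance $k$ only along $k$ rings at consecutive sites and increasing times. For $k\ge V(t-s)$, such a chain exists in $[s,t]$ with probability at most $2e^{-k}$. Hence w.o.p.:
\begin{itemize}
\item[(F)] For every $f$, the value $\Phi_{s,t}f(x)$ is determined by $f$ and the clocks within distance $V(t-s)+2R$ of $x$.
\end{itemize}
The update rules are also invariant under spatial reflection, so each statement below has a mirror image.

\subsection{Bulk estimates}

Let $g(z,\Delta)=(\Delta^2+z^2)/(2\Delta)$. We quote two results, translated into height functions.

\begin{theorem}[{\cite[Section 3 and Appendix B]{ACG}}]\label{thm:tail}
For each $b<1$ there are $C,c>0$ such that, for $\Delta\ge1$, $|z|\le b\Delta$ and $u\ge0$,
\[
\Prob\bigl(|\Sb(0,0;z,\Delta)-g(z,\Delta)|\ge u\Delta^{1/3}\bigr)\le Ce^{-cu}.
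\]
\end{theorem}

The next statement is a marginal of the convergence of the ASEP sheet to the Airy sheet.

\begin{theorem}[\cite{ACH1}]\label{thm:airy}
Fix $b\in(-1,1)$. Put $\chi_T=2^{-1/3}(1-b^2)^{2/3}T^{1/3}$ and $\theta_T=2^{1/3}(1-b^2)^{1/3}T^{2/3}$. As $T\to\infty$, the process
\[
u\mapsto-\chi_T^{-1}\bigl[\Sb(\theta_Tu,0;bT,T)-g(bT-\theta_Tu,T)\bigr]
\]
converges in law, uniformly on compact sets, to the stationary Airy$_2$ process.
\end{theorem}

The bounds on $\nu$ in Theorem~\ref{thm:line} are proved in Section~\ref{sec:range} using only \eqref{eq:sub} and Theorem~\ref{thm:tail}. Everywhere else we assume $0<\nu<1/2$. Define
\[
\lambda(z,\Delta)=\nu\Delta+\beta z,\qquad\psi(z,\Delta)=\frac{(z-\beta\Delta)^2}{\Delta+|z|},\qquad\psi(0,0)=0.
\]
Since $\nu=(1-\beta^2)/2$, the shape function satisfies
\begin{equation}\label{eq:shape}
g(z,\Delta)=\lambda(z,\Delta)+\frac{(z-\beta\Delta)^2}{2\Delta}.
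\end{equation}
Let $\beta'=(3+\beta)/4$. W.o.p., for lattice points with $p'-p=(z,\Delta)$ and $\Delta\ge0$,
\begin{align}
|\Sb(p;p')-g(z,\Delta)|&\le R\Delta^{1/3}\qquad\text{if }\Delta\ge1\text{ and }|z|\le\beta'\Delta,\label{eq:B1}\\
\Sb(p;p')&\ge\lambda(z,\Delta)+c\,\psi(z,\Delta)-R\Delta^{1/3}.\label{eq:B2}
\end{align}
The first bound is Theorem~\ref{thm:tail}. With \eqref{eq:shape}, it gives the second when $|z|\le\beta'\Delta$. When $|z|>\beta'\Delta$, we use
\[
\Sb-\lambda\ge|z|-\lambda\ge(1-\beta)\Bigl(|z|-\frac{1+\beta}2\Delta\Bigr)\ge c(|z|+\Delta).
\]

\subsection{Coupling and reduction}

Given a ring field, we define four other fields. In each one, the clocks not specified are fresh and independent.
\begin{itemize}[nosep]
\item The line field defining $Q$ uses the ring clocks at sites $|x|<L/2$.
\item The bulk field $S^0$ uses them on $\llbracket1,L-1\rrbracket$.
\item The bulk field $S^-$ uses them on $\llbracket1,x_*-1\rrbracket$.
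\item The bulk field $S^+$ uses them on $\llbracket x_*+1,L-1\rrbracket$.
\end{itemize}
In particular, $S^-$ and $S^+$ are independent.

Let $h_s$ be the ring solution started at time $0$ from any configuration of $N$ particles, and put $Z(s)=h_s(0)-\nu s$. We observe it at time $t=\lceil AL\rceil$, where $A$ is a constant fixed in Section~\ref{sec:ring}. Set
\[
\ell=L^{0.9},\quad x^-=x_*,\quad x^+=L-x_*,\quad s^\pm=t-x^\pm/\beta,\quad T^\pm=x^\pm/\beta-\ell.
\]
Thus $s^\pm$ are the departure times of the two characteristics, and $s^+-s^-=d/\beta^2$. Define
\begin{align*}
W^-(z)&=S^-(\beta\ell+z,s^-+\ell;x_*,t)-\lambda(\beta T^--z,T^-),\\
W^+(z)&=S^+(L-\beta\ell-z,s^++\ell;x_*,t)-\lambda(\beta T^+-z,T^+),\\
M^\pm&=\min_{|z|\le L^{0.7}}\bigl\{Z(s^\pm-z/\beta)+W^\pm(z)\bigr\}.
\end{align*}
Theorem~\ref{thm:main} will follow from Theorem~\ref{thm:line} and the next proposition.

\begin{proposition}\label{prop:red}
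Under the assumptions of Theorem~\ref{thm:main}, the following hold w.o.p.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $t-2L/\beta\le s\le s'\le t$, we have $Z(s')-Z(s)=Q(s,s')-\nu(s'-s)+\Ot(1)$.
\item For $0\le x\le L$, we have $h_t(x)-h_t(0)=\min\{\beta x,\ d+\beta(L-x)\}+\Ot(L^{1/2})$.
\item For $|x-x_*|\le L^{0.51}$,
\[
h_t(x)=\nu t+\min\{\beta x+M^-,\ d+\beta(L-x)+M^+\}+O(L^{0.31}).
\]
\end{enumerate}
\end{proposition}

\section{Approximate Geodesics}\label{sec:geo}

\subsection{The variational formula}

For a finite interval $I$, let $f^I(x)=\min_{y\in I}\{f(y)+|x-y|\}$. This function agrees with $f$ on $I$, has slope $-1$ to the left of $I$, and has slope $+1$ to the right. In this subsection, $s\le t$ are real and $\Phi=\Phi_{s,t}$.

\begin{lemma}\label{lem:over}
Consider a bulk or line field. Fix $f$, integers $a\le m\le b$, and $k\ge1$. Put
\[
A_1=\Phi f^{[a,m]}-\Phi f^{[a,b]}\ge0,\qquad A_2=\Phi f^{[m,b]}-\Phi f^{[a,b]}\ge0.
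\]
With probability at least $1-Cq^k$, every $x$ with $A_1(x)>0$ and $A_2(x)>0$ satisfies $A_1(x)+A_2(x)\le8k$.
\end{lemma}

\begin{proof}
The configurations of $f^{[a,m]}$, $f^{[a,b]}$ and $f^{[m,b]}$ satisfy $\eta_1\le\eta\le\eta_2$, and the dynamics preserves this order. Call a site a discrepancy if $\eta_1=0$ and $\eta_2=1$ there. Call it occupied or vacant according to $\eta$. The discrepancies are finite in number and conserved. Label them in increasing order, so that those initially to the right of $m$ have labels $i\ge1$. Let $\zeta(i)$ indicate that discrepancy $i$ is occupied. Initially $\zeta(i)=\mathbf 1_{i\ge1}$. At time $t$, $A_1(x)/2$ counts the occupied discrepancies at sites $\le x$, and $A_2(x)/2$ counts the vacant ones at sites $>x$.

Rings of a bond that joins two discrepancies do not affect $(\eta_1,\eta_2)$. All other rings leave $\zeta$ unchanged. So, conditionally on the trajectory of $(\eta_1,\eta_2)$, the process $\zeta$ is an exclusion process on the labels, with time-dependent rates. On every bond and at every time, its left rate is $q$ times its right rate. This remains true at the slow bond.

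Consequently, the product measure with odds $\Prob(\zeta'(i)=1)/\Prob(\zeta'(i)=0)=q^{-i-k}$ is invariant. Run $\zeta'$ from this measure with the same rings. Outside an event of probability $Cq^k$, we have $\zeta'\ge\zeta$ initially, and hence at time $t$. Outside another such event, $\zeta'(i)=0$ at time $t$ for all $i\le-2k$. Then no label $i\le-2k$ is occupied. Symmetrically, no label $i>2k$ is vacant.

If $A_1(x)$ and $A_2(x)$ are both positive, all the discrepancies that they count therefore have labels in $(-2k,2k]$.
\end{proof}

\begin{lemma}\label{lem:comp}
Consider a bulk or line field. Let $f$ be independent of the clocks after time $s$, let $t-s\le2n^2$, and fix $x$. The following hold w.o.p.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is $y$ with $|y-x|\le V(t-s)+2R$ and $f(y)+S(y,s;x,t)\le\Phi f(x)+R^2$.
\item Fix $a<b$ in $\llbracket-n^2,n^2\rrbracket$. If $f(y)+S(y,s;x,t)>\Phi f(x)+2R^2$ for all $y\notin(a,b)$, then $\Phi f(x)=\Phi f^{[a,b]}(x)$.
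\end{enumerate}
Part \textup{(a)} also holds for the ring field when $t-s\le L/(8V)$.
\end{lemma}

\begin{proof}
Let $I$ be a fixed interval of polynomial length. Halve it repeatedly until all pieces have the form $[y,y+1]$. For such a piece, $f^{[y,y+1]}$ is a shifted wedge. Apply Lemma~\ref{lem:over} with $k=R$ at every split. Each of the $O(\log n)$ rounds loses at most $8R$, so w.o.p.
\begin{equation}\label{eq:comp}
\Phi f^I(x)\ge\min_{y\in I}\{f(y)+S(y,s;x,t)\}-R^2.
\end{equation}
If $I$ contains the window in (F), then $\Phi f^I(x)=\Phi f(x)$. Taking $I$ to be that window proves (a).

For (b), take $I=[a_0,b_0]$ containing both the window and $[a,b]$, and split it at $a$. By \eqref{eq:comp} for $[a_0,a]$ and the hypothesis, $A_1(x)>R^2>8R$. Lemma~\ref{lem:over} forces $A_2(x)=0$, which means $\Phi f^{[a,b_0]}(x)=\Phi f(x)$. Splitting $[a,b_0]$ at $b$ and arguing in the same way gives the claim.

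For the ring, the window in (F) is shorter than $L$. On it the clocks agree with those of a bulk field or of a translated line field, so (a) transfers.
\end{proof}

\subsection{Construction of paths}

Let $h$ be a wedge solution or the ring solution, and write $h(p)=h_u(x)$ for $p=(x,u)$. The \emph{slack} of two points in time order is
\[
e(p,p')=h(p)+S(p;p')-h(p').
\]
By \eqref{eq:sub}, it is nonnegative and satisfies $e(p,p'')\le e(p,p')+e(p',p'')$.

\begin{definition}[Approximate geodesic]
An approximate geodesic for $h$ is a path in $\Z^2$ with steps $(\pm1,0)$ and $(0,1)$ such that $e(p,p')\le R^4$ whenever $p$ precedes $p'$ on the path.
\end{definition}

\begin{lemma}\label{lem:geo}
W.o.p.\ the following holds. Let $p_0,\dots,p_k$ be a bounded number of lattice points in time order, with space coordinates at most $n^2/2$ in absolute value and times in $[0,Cn]$. Suppose that $e(p_{i-1},p_i)\le R^3$ for each $i$. For the ring, suppose also that the time gaps are at most $L/(8V)$. Then some approximate geodesic passes through $p_0,\dots,p_k$.

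In particular, every such point is the end of an approximate geodesic that starts at the tip of the wedge or, for the ring solution, at time $0$.
\end{lemma}

\begin{proof}
If $p_{i-1}$ and $p_i$ have the same time, join them horizontally. Otherwise, halve their time interval repeatedly. Suppose that the points $p,p''$ at the ends of an interval have been chosen. Lemma~\ref{lem:comp}(a), applied to the wedge solution from $p$, gives a point $p'$ at the middle time with
\[
S(p;p')+S(p';p'')\le S(p;p'')+R^2.
\]
Equivalently, $e(p,p')+e(p',p'')\le e(p,p'')+R^2$. Both terms on the left are nonnegative, so each is at most $e(p,p'')+R^2$.

After $O(\log n)$ rounds we have a point $(\Gamma_u,u)$ at every integer time. Every interval of the construction has slack at most $2R^3$. Every integer interval is a union of $O(\log n)$ of these, so it has slack $O(R^3\log n)$.

Join $(\Gamma_u,u)$ horizontally to $(\Gamma_{u+1},u)$, and then vertically to $(\Gamma_{u+1},u+1)$. Slack is additive along a monotone horizontal segment. For a point $p=(z,u)$ of this segment,
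\[
|z-\Gamma_u|+S(p;\Gamma_{u+1},u+1)\le|\Gamma_{u+1}-\Gamma_u|+R\le S(\Gamma_u,u;\Gamma_{u+1},u+1)+R.
\]
So inserting $p$ adds at most $R$ to the total slack of this time step. All slacks on the path are thus $O(R^3\log n)$, which is less than $R^4$.

For the last assertion, the slack from the tip of a wedge to any point is zero. For the ring, apply Lemma~\ref{lem:comp}(a) backwards over a bounded number of time blocks.
\end{proof}

The next lemma moves an approximate geodesic from one field to another.

\begin{lemma}\label{lem:transfer}
Let $p_i=(x_i,u_i)$, $0\le i\le k$, lie in order on an approximate geodesic for $h$. Let $S'$ belong to a second field. Suppose that for each $i\ge1$ the two fields agree within distance $V(u_i-u_{i-1})+2R$ of $x_i$. Then, on the event \textup{(F)},
\[
h(p_k)-h(p_0)\ge S'(p_0;p_k)-kR^4.
\]
\end{lemma}

\begin{proof}
By (F), $S'(p_{i-1};p_i)=S(p_{i-1};p_i)\le h(p_i)-h(p_{i-1})+R^4$. Sum over $i$ and apply \eqref{eq:sub} to $S'$.
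\end{proof}

\section{Proof of Theorem~\ref{thm:line}}

\subsection{The range of $\nu$}\label{sec:range}

By \eqref{eq:sub}, $a(t)=\E Q(0,t)$ is subadditive. So $\nu$ exists and $a(t)\ge\nu t$. Counting up rings at the origin gives $\nu\le2r/(1-q)$.

For the other bounds we use the censoring inequality of Peres and Winkler \cite{PW}. It states that, for a finite monotone spin system started from its minimal configuration, omitting heat-bath updates makes the configuration stochastically smaller. With the clocks restricted to $|x|<k$, our dynamics is such a system, and the wedge is its minimal configuration. A line field is an independent thinning of a bulk field. A bulk field run at speed $r$ is an independent thinning of a line field. Letting $k\to\infty$ gives
\[
\E\Sb(0,0;0,rt)\le a(t)\le\E\Sb(0,0;0,t).
\]
Theorem~\ref{thm:tail} now yields $r/2\le\nu\le1/2$.

\subsection{Pinning}

Put $w=R^5$. A \emph{stretch} is a segment of an approximate geodesic that is contained in $\{x\ge w\}$ for the line, or in $\{w\le x\le L-w\}$ for the ring.

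\begin{lemma}\label{lem:pin}
There is $C_0=C_0(q,r)$ such that the following hold w.o.p., for the line and for the ring.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $(y,s)$ precedes $(x,u)$ on a stretch, then $u-s\le C_0(x+y)$.
\item A stretch that begins and ends on $\{x=w\}$ is contained in $\{x\le R^7\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z=x-y$ and $\Delta=u-s$. Cut the stretch into pieces of duration at most $w/(2V)$. Apply Lemma~\ref{lem:transfer} with a bulk field that agrees with the given field on $\{x\ge1\}$ for the line, or with $S^0$ for the ring. By \eqref{eq:B2},
\begin{equation}\label{eq:crude}
h_u(x)-h_s(y)\ge\lambda(z,\Delta)+c\,\psi(z,\Delta)-C\Delta/R-CR^4.
\end{equation}

For an upper bound, fix $\varepsilon>0$ and choose an integer $b$ with $a(b)\le(\nu+\varepsilon/2)b$. Cut $[s,u]$ into blocks of length $b$. The values of $Q$ on full blocks are i.i.d.\ and have exponential moments. By (F), the ring and the line have the same block values. So \eqref{eq:sub} and a Chernoff bound give $S(0,s;0,u)\le(\nu+\varepsilon)\Delta+R$ w.o.p. Hence
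\[
h_u(x)-h_s(y)\le x+y+(\nu+\varepsilon)\Delta+R.
\]
If $|z|\le\beta\Delta/2$, then $\psi(z,\Delta)\ge\beta^2\Delta/8$. For small $\varepsilon$, the two bounds and $x,y\ge R^5$ then give $\Delta\le C(x+y)$. If $|z|>\beta\Delta/2$, the same conclusion is immediate. This proves (a).

In (b), let $p,p'$ be the ends of the stretch. By (a) its duration is at most $2C_0w$, so $h(p')-h(p)\le CR^6$. Any point $p''=(x,u)$ of the stretch satisfies
\[
2(x-w)\le S(p;p'')+S(p'';p')\le h(p')-h(p)+2R^4.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:add}
For the line field, w.o.p., all integers $0\le s\le u\le t\le n$ satisfy
\begin{gather}
S(0,s;y,u)+S(y,u;0,t)>Q(s,t)+R^3\qquad\text{for all }|y|>R^7,\label{eq:margin}\\
0\le\Theta(s,u,t):=Q(s,u)+Q(u,t)-Q(s,t)\le R^8.\label{eq:add}
\end{gather}
\end{lemma}

\begin{proof}
For $|y|>n^2/2$, \eqref{eq:margin} follows from $S(0,s;y,u)\ge|y|$ and $Q(s,t)\le Rn$. Suppose that it fails for a smaller $y$. Then Lemma~\ref{lem:geo} gives an approximate geodesic through $(0,s)$, $(y,u)$ and $(0,t)$. This contradicts Lemma~\ref{lem:pin}(b) or its mirror image.

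By Lemma~\ref{lem:comp}(a), the left side of \eqref{eq:margin} is at most $Q(s,t)+R^2$ for some $y$. This $y$ must satisfy $|y|\le R^7$. The Lipschitz bound in space now gives \eqref{eq:add}.
\end{proof}

\subsection{Moments and the central limit theorem}

The variable $\Theta(s,u,t)$ is at most a constant times the number of rings at the origin during $[s,t]$. Applying Lemma~\ref{lem:add} with $n=t-s$ therefore gives
\begin{equation}\label{eq:theta}
\|\Theta(s,u,t)\|_p\le C_p\log^{16}(2+t-s),\qquad p\ge1.
\end{equation}
In particular $a(2t)\ge2a(t)-C\log^{16}(2+t)$. Summing over dyadic scales, we obtain
\begin{equation}\label{eq:mean}
\nu t\le a(t)\le\nu t+C\log^{16}(2+t).
\end{equation}

Let $v(t)=(\Var Q(0,t))^{1/2}$. Values of $Q$ on disjoint time intervals are independent, so for integers $k,t\ge1$,
\[
|v(kt)-\sqrt k\,v(t)|\le Ck\log^{16}(2+kt).
\]
Taking $k=2$ shows that $\sigma(t)=\lim_{j}v(2^jt)/\sqrt{2^jt}$ exists. Taking general $k$ shows that $\sigma(kt)=\sigma(t)$. So $\sigma(t)$ is a constant $\sigma$, and
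\begin{equation}\label{eq:var}
v(t)=\sigma\sqrt t+O\bigl(\log^{16}(2+t)\bigr).
\end{equation}

For $t=2^k$, repeated halving expresses $Q(0,t)$ as the sum of its values on unit intervals, minus $2^{k-j}$ i.i.d.\ terms $\Theta$ for each $1\le j\le k$. By \eqref{eq:theta} and the Marcinkiewicz--Zygmund inequality, its centered $L^p$ norm is at most $C_p\sum_{j\ge0}2^{(k-j)/2}(j+1)^{16}$. General $t$ is handled by binary expansion. With \eqref{eq:mean} and Markov's inequality, this gives
\begin{equation}\label{eq:conc}
\|Q(0,t)-\nu t\|_p\le C_p\sqrt t,\qquad Q(s,s')-\nu(s'-s)=\Ot\bigl(\sqrt{s'-s}\bigr).
\end{equation}

Finally, cut $[0,t]$ into blocks of length $\lceil t^{2/3}\rceil$. By \eqref{eq:theta}--\eqref{eq:conc}, $Q(0,t)-\nu t$ differs from the sum of the centered values on full blocks by $o(\sqrt t)$ in $L^1$. Lyapunov's theorem gives the central limit theorem. Real values of $t$ follow by rounding.

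\subsection{Positivity of the variance}

By \eqref{eq:mean} and the mean value theorem, for large $n$ there is a real $t\in[n/2,n]$ with $a'(t)\ge\nu/2$. Let $F=Q(0,t)$, and let $\mu$ be the intensity measure of all clocks during $[0,t]$. Let $D_\omega F$ be the change in $F$ caused by adding a ring $\omega$. By monotonicity, $|D_\omega F|\le2$.

Multiplying all rates by a constant is the same as multiplying $t$ by it. The Russo and Mecke formulas for Poisson processes \cite{LP} therefore give
\[
ta'(t)=\int\E[D_\omega F]\,\mu(d\omega),\qquad
\operatorname{Cov}(F,N_\Lambda)=\int_\Lambda\E[D_\omega F]\,\mu(d\omega),
\]
where $N_\Lambda$ counts the rings in a set $\Lambda$ of finite measure. The first integral converges absolutely, because a ring at $x$ with $|x|\ge Vn$ matters with probability at most $2e^{-|x|}$.

Let $I=[-R^7-1,R^7+1]$, and let $\Lambda$ consist of the rings at sites of $I$. Consider a ring $\omega$ at a site outside $I$ and a time $u$. Let $f$ and $f'$ be the solutions at time $u$ without and with this ring. They agree on $I$ and differ by at most $2$. By \eqref{eq:margin} and the Lipschitz bounds in time, both satisfy the hypothesis of Lemma~\ref{lem:comp}(b) for $I$ and $x=0$, w.o.p. Since $f^I=(f')^I$, it follows that $D_\omega F=0$ w.o.p., uniformly in $\omega$.

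The complement of $\Lambda$ thus contributes $o(1)$ to the first integral. By the Cauchy--Schwarz inequality,
\[
\Var F\ge\frac{(\nu t/2-o(1))^2}{\mu(\Lambda)}\ge\frac{cn}{R^7}.
\]
If $\sigma$ were zero, \eqref{eq:var} would bound $\Var F$ by a power of $\log n$. Hence $\sigma>0$, and Theorem~\ref{thm:line} is proved.\qed

\section{Proof of Proposition~\ref{prop:red}}\label{sec:ring}

By Lemma~\ref{lem:pin}(a), a stretch on the ring lasts at most $C_1L$, where $C_1=2C_0$. We fix
\[
A=2C_1+2/\beta+1,\qquad t_b=\lceil C_1L\rceil+1.
\]
A \emph{zone} is the set of sites within distance $w$ of a point of $L\Z$. Translation by $L$ preserves approximate geodesics. The reflection $x\mapsto L-x$ exchanges the two sides of the shock and replaces $d$ by $-d$. All statements in this section hold w.o.p.

\subsection{Geodesics on the ring}

Cut a time interval $[s,s']\subset[0,t]$ into boundedly many blocks of length at most $L/(8V)$. On each block, $\Sr(0,\cdot;0,\cdot)=Q$ by (F). Hence \eqref{eq:sub} and \eqref{eq:add} give
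\begin{equation}\label{eq:Zup}
h_{s'}(0)-h_s(0)\le Q(s,s')+\Ot(1).
\end{equation}

\begin{lemma}\label{lem:leg}
A stretch that starts at $(w,\tau)$ is contained in $\{x\le(1-\delta/4)L\}$. If $p$ precedes $p'$ on it, then
\[
h(p')-h(p)\ge S^0(p;p')-R^5.
\]
\end{lemma}

\begin{proof}
Let $(x,u)$ lie on the stretch. By \eqref{eq:crude},
\[
h_u(x)-h_\tau(0)\ge\nu(u-\tau)+\beta x-o(L).
\]
By periodicity, $h_u(x)\le h_u(0)+d+L-x$. So \eqref{eq:Zup} and \eqref{eq:conc} give
\[
h_u(x)-h_\tau(0)\le\nu(u-\tau)+d+L-x+o(L).
\]
Therefore $(1+\beta)(L-x)\ge\beta L-d-o(L)\ge\delta L-o(L)$, which proves the first claim.

Together with Lemma~\ref{lem:pin}(a), this shows that a point of the stretch at time $u$ is at distance at least $c(u-\tau+w)$ from $L\Z$. Cut the stretch each time $u-\tau+w$ grows by a fixed factor close enough to one. This produces $O(\log L)$ pieces that satisfy the hypothesis of Lemma~\ref{lem:transfer} for $S^0$. The second claim follows.
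\end{proof}

By Lemma~\ref{lem:leg} and its mirror image, an approximate geodesic never visits two different zones. Consider one from time $0$ to $(0,s')$, where $s'\ge t_b$. It enters a zone by time $t_b$, and this must be the zone of $0$. By Lemma~\ref{lem:pin}(b), it stays in $\{|x|\le R^7\}$ afterwards. So on each block $[u,u']\subset[t_b,s']$ of length at most $L/(8V)$,
\[
h_{u'}(0)-h_u(0)\ge\Sr(0,u;0,u')-\Ot(1)=Q(u,u')-\Ot(1).
\]
Summing over blocks gives the reverse of \eqref{eq:Zup}. With \eqref{eq:conc}, we conclude that for $t_b\le s\le s'\le t$,
\begin{equation}\label{eq:Z}
Z(s')-Z(s)=Q(s,s')-\nu(s'-s)+\Ot(1)=\Ot\bigl(1+\sqrt{s'-s}\bigr).
\end{equation}
This proves Proposition~\ref{prop:red}(a).

\subsection{Transport along characteristics}

Consider an approximate geodesic from time $0$ to $(x,t)$, where $w<x<L-w$. Its last point in a zone is $(w,\tau)$ or $(L-w,\tau)$, for some $\tau\ge t-C_1L$. We call the rest of the path a \emph{left leg} or a \emph{right leg}, respectively.

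\begin{lemma}\label{lem:char}
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $0\le y\le(1-\delta/4)L$ and $t_b+y/\beta\le u\le t$, then
\[
h_u(y)\le\nu u+\beta y+Z(u-y/\beta)+\Ot(1+y^{1/3}).
\]
\item Let $(y,u)$ lie on a left leg that starts at $(w,\tau)$, and put $\zeta=y-\beta(u-\tau)$. Then
\begin{align}
h_u(y)&\ge\nu u+\beta y+Z(\tau)+c\zeta^2/y-\Ot(y^{1/3}),\label{eq:low1}\\
h_u(y)&\ge\nu u+\beta y+Z(u-y/\beta)+c\zeta^2/y-\Ot(y^{1/3}).\label{eq:low2}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), follow the straight line from $(0,u-y/\beta)$ to $(y,u)$. Its part within distance $w$ of the origin costs $\Ot(1)$, by the Lipschitz bounds. Cut the rest into $O(\log L)$ pieces, each with duration at most a small constant times its distance from $L\Z$. On each piece, (F), \eqref{eq:B1} and \eqref{eq:shape} give $\Sr=S^0\le\lambda+\Ot(y^{1/3})$. Now sum, using \eqref{eq:sub} and the linearity of $\lambda$.

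For (b), we have $u-\tau\le Cy$ by Lemma~\ref{lem:pin}(a). So \eqref{eq:low1} follows from Lemma~\ref{lem:leg} and \eqref{eq:B2}. Our choice of $A$ ensures $u-y/\beta\ge t_b$. Hence \eqref{eq:Z} gives $Z(\tau)-Z(u-y/\beta)=\Ot(1+|\zeta|^{1/2})$. By Young's inequality,
\[
K|\zeta|^{1/2}\le\frac{c\zeta^2}{2y}+CK^{4/3}y^{1/3}\qquad\text{for all }K>0.
\]
This turns \eqref{eq:low1} into \eqref{eq:low2}, with a smaller $c$.
\end{proof}

By \eqref{eq:Z}, every value of $Z$ in Lemma~\ref{lem:char} equals $Z(t)+\Ot(L^{1/2})$. Take $u=t$. Part (a) and its mirror image give the upper bound in Proposition~\ref{prop:red}(b), for $x\le x_*$ and $x\ge x_*$ respectively. The bound \eqref{eq:low2} or its mirror image gives the lower bound. Inside the zones the claim follows from the Lipschitz bound. This proves Proposition~\ref{prop:red}(b).

\subsection{Proof of Proposition~\ref{prop:red}(c)}

Let $|x-x_*|\le L^{0.51}$, $t_0=s^-+\ell$ and $t_1=t-\ell$. Write $y(u)=x_*-\beta(t-u)$ for the left characteristic, so that $y(t_0)=\beta\ell$. We need two comparisons near this line.

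First, suppose that $|y_1-y(t_1)|\le CL^{0.7}$. By (F), \eqref{eq:B1} and \eqref{eq:shape},
\begin{equation}\label{eq:last}
\Sr(y_1,t_1;x,t)=S^0(y_1,t_1;x,t)=S^-(y_1,t_1;x_*,t)+\beta(x-x_*)+O(L^{0.31}).
\end{equation}
Indeed, the random errors are $O(R\ell^{1/3})$, and the quadratic terms in \eqref{eq:shape} differ by $O(L^{0.7}L^{0.51}/\ell)$.

Second, a path that stays within $CL^{0.7}$ of $y(\cdot)$ during $[t_0,t_1]$ stays at distance at least $\beta\ell/2$ from both $0$ and $x_*$. For such a path, Lemma~\ref{lem:transfer} passes between the ring field and $S^-$, in either direction, with $O(L/\ell)$ pieces. The error is $\Ot(L^{0.1})$.

\medskip\noindent\emph{Lower bound.} Suppose that an approximate geodesic to $(x,t)$ ends in a left leg, which starts at time $\tau$. Comparing \eqref{eq:low2} with Lemma~\ref{lem:char}(a) at $(x,t)$ gives $\tau=t-x/\beta+\Ot(L^{2/3})$. By \eqref{eq:Z} and Lemma~\ref{lem:char}(a), it follows that
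\[
h_t(x)\le\nu t+\beta x+Z(\tau)+\Ot(L^{1/3}).
\]
For a point $(y,u)$ of the leg, Lemma~\ref{lem:leg} and \eqref{eq:B2} give
\[
h_t(x)-h_u(y)\ge\lambda(x-y,t-u)-\Ot(L^{1/3}).
\]
Adding \eqref{eq:low1} and comparing, we find $\zeta^2/y=\Ot(L^{1/3})$. So the whole leg lies within $\Ot(L^{2/3})$ of $y(\cdot)$, and $\tau<t_0$.

Choose points $(y_0,t_0)$ and $(y_1,t_1)$ on the leg. We use \eqref{eq:low2} up to time $t_0$, the second comparison on $[t_0,t_1]$, and \eqref{eq:last} afterwards. This gives
\begin{align*}
h_t(x)\ge{}&\nu t_0+\beta y_0+Z(t_0-y_0/\beta)+S^-(y_0,t_0;y_1,t_1)\\
&+S^-(y_1,t_1;x_*,t)+\beta(x-x_*)-O(L^{0.31}).
\end{align*}
Write $y_0=\beta\ell+z$, so that $|z|\le L^{0.7}$. By \eqref{eq:sub}, the right side is at least $\nu t+\beta x+M^--O(L^{0.31})$. For a right leg, the mirror argument gives $h_t(x)\ge\nu t+d+\beta(L-x)+M^+-O(L^{0.31})$.

\medskip\noindent\emph{Upper bound.} Let $z$ attain $M^-$, and put $y_0=\beta\ell+z$. Take an approximate geodesic of the field $S^-$ from $(y_0,t_0)$ to $(x_*,t)$. By \eqref{eq:B1}, $S^-(y_0,t_0;x_*,t)$ exceeds the corresponding value of $\lambda$ by $O(L^{0.4})$. Apply \eqref{eq:B2} to the two parts of the path on either side of any one of its points. This bounds $\psi$ of the first part by $O(L^{0.4})$, so the path stays within $CL^{0.7}$ of $y(\cdot)$.

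Let $(y_1,t_1)$ lie on the path. The two comparisons and \eqref{eq:sub} give
\[
\Sr(y_0,t_0;x,t)\le S^-(y_0,t_0;x_*,t)+\beta(x-x_*)+O(L^{0.31}).
\]
Adding the bound on $h_{t_0}(y_0)$ from Lemma~\ref{lem:char}(a), we obtain $h_t(x)\le\nu t+\beta x+M^-+O(L^{0.31})$. The mirror bound holds as well, which completes the proof.\qed

\section{Phase Transition of the Shock Fluctuations}

We now prove Theorem~\ref{thm:main}. Start the ring from $\pi$, so that the configuration at time $t$ also has law $\pi$.

We first replace $Z$ by a random walk. Cut the interval $\{s:|s-s^\pm|\le2L^{0.7}/\beta\}$ into blocks of length $b=\lceil L^{0.45}\rceil$. There are $O(L^{0.25})$ blocks. By \eqref{eq:Z} and \eqref{eq:mean}--\eqref{eq:conc}, we have the following approximation.
\begin{itemize}
\item[(RW)] On this interval, $Z(\cdot)-Z(s^\pm)$ is uniformly within $\Ot(L^{0.25})$ of a two-sided random walk that takes one step per block. The steps are i.i.d.\ and centered, with variance $(\sigma^2+o(1))b$ and fourth moment $O(b^2)$.
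\end{itemize}

\begin{lemma}\label{lem:loc}
Let $U^\pm(z)=L^{-1/3}\bigl[Z(s^\pm-z/\beta)-Z(s^\pm)+W^\pm(z)\bigr]$. There is $c>0$ such that
\[
\lim_{K\to\infty}\limsup_{L\to\infty}\Prob\bigl(U^\pm(z)<cz^2L^{-4/3}-K\text{ for some }|z|\le L^{0.7}\bigr)=0.
\]
Moreover, $U^\pm(0)$ is tight.
\end{lemma}

\begin{proof}
Tightness of $U^\pm(0)$ follows from Theorem~\ref{thm:tail}. For the main claim we treat the left side. Write $T=T^-$ and $t_0=s^-+\ell$.

Let $I$ be an interval of length at most $L^{2/3}$ within distance $L^{0.7}$ of $\beta\ell$, and let $y_c$ be its center. Put
\[
G_I=-L^{-1/3}\min_{y\in I}\bigl\{S^-(y,t_0;x_*,t)-g(x_*-y,T)\bigr\}.
\]
We bound its upper tail by the standard device of stepping back in time. Let $\hat y$ be the first minimizer, and put $y^\circ=2y_c-x_*$. For $y\in I$,
\[
g(y-y^\circ,T)+g(x_*-y,T)-g(x_*-y^\circ,2T)=(y-y_c)^2/T\le CL^{1/3}.
\]
The clocks before $t_0$ are independent of $(\hat y,G_I)$. So, by Theorem~\ref{thm:tail}, with conditional probability at least $1/2$,
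\[
S^-(y^\circ,t_0-T;\hat y,t_0)\le g(\hat y-y^\circ,T)+CL^{1/3}.
\]
On this event, \eqref{eq:sub} gives
\[
S^-(y^\circ,t_0-T;x_*,t)\le g(x_*-y^\circ,2T)+(C-G_I)L^{1/3}.
\]
A second use of Theorem~\ref{thm:tail} yields $\Prob(G_I>k)\le Ce^{-ck}$.

Now consider $jL^{2/3}\le|z|<(j+1)L^{2/3}$. By \eqref{eq:shape}, $W^-(z)$ is the sum of the bulk fluctuation just estimated and $z^2/(2T)$. The latter is at least $c'j^2L^{1/3}$. By Kolmogorov's inequality, the walk in (RW) exceeds $kL^{1/3}$ in absolute value on this range with probability at most $C(j+1)/k^2$. For small $c$, the probability in the lemma is therefore at most
\[
o(1)+C\sum_{j\ge0}\Bigl(e^{-c(K+j^2)}+\frac{j+1}{(K+j^2)^2}\Bigr).
\]
The sum tends to zero as $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\Xi=x_*+(M^+-M^-)/(2\beta)$. Proposition~\ref{prop:red}(c) says that, for $|x-x_*|\le L^{0.51}$, the height $h_t(x)$ equals a random constant minus $\beta|x-\Xi|$, up to $O(L^{0.31})$. By \eqref{eq:Z} and \eqref{eq:B1}, $\Xi=x_*+\Ot(L^{1/2})$. By Proposition~\ref{prop:red}(b), $X=x_*+\Ot(L^{1/2})$. Both points thus lie in the window, and w.o.p.
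\begin{equation}\label{eq:X}
X-x_*=\frac{M^+-M^-}{2\beta}+O(L^{0.31}).
\end{equation}
Together with Proposition~\ref{prop:red}(b), this also proves (i).

For (iii), Lemma~\ref{lem:loc} shows that $(M^\pm-Z(s^\pm))/L^{1/3}$ is tight. Since $L^{1/3}=o(|d|^{1/2})$, we may replace $M^+-M^-$ in \eqref{eq:X} by $Z(s^+)-Z(s^-)$. Recall that $s^+-s^-=d/\beta^2$. By Proposition~\ref{prop:red}(a) and Theorem~\ref{thm:line},
\[
\frac{Z(s^+)-Z(s^-)}{|d|^{1/2}}\xrightarrow{d}\mathcal N(0,\sigma^2/\beta^2).
\]
Dividing by $2\beta$ gives (iii).

For (ii), we have $T^\pm\sim L/(2\beta)$. With $b=\beta$, the scales of Theorem~\ref{thm:airy} are asymptotic to
\[
\chi=(\nu^2L/\beta)^{1/3},\qquad\theta=(\nu L^2/\beta^2)^{1/3}=\chi^2/\nu.
\]
By that theorem and \eqref{eq:shape}, $-W^\pm(\theta u)/\chi$ converges to $\mathcal A^\pm(u)-u^2$. By (RW) and Donsker's theorem for triangular arrays,
\[
-\chi^{-1}\bigl[Z(s^--\theta u/\beta)-Z(s^-)\bigr]\xrightarrow{d}\kappa B(u),
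\qquad\kappa^2=\frac{\sigma^2\theta}{\beta\chi^2}=\frac{\sigma^2}{\nu\beta}.
\]
All three convergences are uniform on compact sets. Moreover,
\[
s^+-\theta u/\beta=s^--\theta(u-\alpha_L)/\beta,\qquad\alpha_L=\frac d{\beta\theta}\to\alpha.
\]

The three processes are independent. Indeed, since $|s^+-s^-|=O(L^{2/3})$, the values of $Z$ that enter $M^\pm$ depend only on the evolution before time $\min\{s^-,s^+\}+\ell$. The processes $W^-$ and $W^+$ depend only on later clocks, in two independent fields.

By Lemma~\ref{lem:loc}, the minimizers of $M^\pm$ are tight on the scale $\theta$. The bound of that lemma passes to the limit, so the limiting suprema are also finite and attained. Therefore $(M^+-M^-)/\chi$ converges in distribution to $\xi_{\kappa,\alpha}$. Since $\chi/(2\beta)=\nu^{2/3}L^{1/3}/(2\beta^{4/3})$, the convergence in (ii) follows from \eqref{eq:X}.

Finally, condition on $B$. The two suprema in $\xi_{\kappa,\alpha}$ are then independent. The first is finite and at least $\mathcal A^-(0)$, whose law has support unbounded above. So the first supremum is not constant, and neither is $\xi_{\kappa,\alpha}$.
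\end{proof}

\end{document}
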